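\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\def\pr{\noindent\textit{Proof} : }
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\H{\mathrm{H}}
\def\O{\mathcal{O}}
\def\N{\mathcal{N}}
\def\Sym{\mathsf{S}}
\def\AJ{\mathrm{AJ}}
\def\Cl{\mathrm{Cl}}

\begin{document}
\title{The Clemens--Griffiths criterion for all smooth Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The intermediate Jacobian $JX$ of a smooth complex Fano threefold $X$ is a principally polarized abelian variety. When $X$ is rational, $JX$ is a product of Jacobians of curves (\cite{CG}, Cor.~3.26; we allow products with one factor, or none). In this paper we prove the converse.

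What has to be shown is that $JX$ is not such a product for \emph{any} member of the irrational families. Degeneration arguments give this for a general member \cite{B1,T}. Large automorphism groups settle some individual cases: Beauville's symmetric intersection of a quadric and a cubic \cite{B2}, the Klein quartic \cite{F}, and the Gushel--Mukai example of \cite{DM}. Zhang \cite{Z} has recently surveyed the problem. He lists five families in which it remains open: sextic double solids, quartics, intersections of a quadric and a cubic, Gushel--Mukai threefolds, and double Veronese cones. We treat all five. In particular the theorem of \cite{B2} holds for every smooth intersection of a quadric and a cubic in $\P^5$. Many of these threefolds are known to be irrational, through birational rigidity \cite{IM,IP} or quantum cohomology \cite{CCK}, but those proofs do not decide whether $JX$ is a Jacobian.

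We find a singular point of the theta divisor whose tangent cone is incompatible with the Riemann--Kempf theorem. The point is attached to a few lines of $X$, by means of a canonical translate of the theta divisor; the idea of this translate is due to Witten \cite{W} and Hopkins--Singer \cite{HS}. As with Klein's sigma functions, the leading Taylor coefficient of the theta function is a polynomial in the equations of $X$. Its degree turns out to be $0$ in all cases but one, and this is what gives access to every $X$. A degeneration, in the spirit of Collino \cite{Co} and Bardelli \cite{Ba}, shows that the coefficient is nonzero.

\section*{The result}

We consider smooth threefolds of six types:
\begin{itemize}
\item the double covers $w^2=F$ of $P=\P^3$ with $\deg F=6$ (type $V_2$), of a smooth quadric $P\subset\P^4$ with $\deg F=4$ (type $V_4'$), and of $P=\P(1,1,1,2)$ with $\deg F=6$ (type $V_1$);
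\item the quartics in $P=\P^4$ (type $V_4$), the complete intersections of degrees $(2,3)$ in $P=\P^5$ (type $V_6$), and those of degrees $(1,1,2)$ in $P=\mathrm{Gr}(2,5)$ (type $V_{10}$).
\end{itemize}

\begin{thm}
For every smooth threefold $X$ of one of these types, the principally polarized abelian variety $JX$ is not a product of Jacobians.
\end{thm}

\begin{cor}
A smooth complex Fano threefold is rational if and only if its intermediate Jacobian is a product of Jacobians.
\end{cor}
\pr Both properties are birationally invariant \cite{CG}. By the classification (\cite{IP}, Ch.~12; see \cite{Z}, \S 3), an irrational Fano threefold is birational to a smooth threefold in the following list:
\begin{itemize}
\item one of our six types;
\item a special Gushel--Mukai threefold, which is birational to its period partners of type $V_{10}$ (\cite{DK}, \S 4);
\item a cubic, a quartic double solid, an intersection of three quadrics, or an irrational standard conic bundle over $\P^2$ or $\P^1\times\P^1$.
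\end{itemize}
In the last four cases $JX$ is never a product of Jacobians, by \cite{CG}, \cite{V1}, \cite{B1} and \cite{S} respectively.\qed

\medskip
We now fix the notation. Let $h$ be the class of $\O(1)$. The equations of a complete intersection are $F_1,\dots,F_r$, in the above order, and we put $F=F_r$. The coordinates on $\P(1,1,1,2)$ are $(x,y)$, and a \emph{line} in it is given by $l(x)=0$, $y=g(x)$, with $l$ linear. A line in a double cover is a curve $w=c$ lying over a line of $P$ on which $F=c^2$; we use the same letter for both. We will use $n$ lines $\ell_i$ of $X$ and a homologically trivial cycle $a$, as follows ($\sigma_2,\sigma_{11}$ are Schubert cycles):
\[
\begin{array}{c|cccc|l}
 &\dim JX& k& n& m& \qquad a\\ \hline
V_2&52&5&5&6&2(\ell_1+\dots+\ell_5)-5h^2\\
V_4'&30&3&4&4&2(\ell_1+\dots+\ell_4)-2h^2\\
V_1&21&4&2&4&2(\ell_1-\ell_2)\\
V_4&30&3&4&4&2(\ell_1+\ell_2+\ell_3-\ell_4)-h^2\\
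V_6&20&2&3&3&2(\ell_1+\ell_2+\ell_3)-h^2\\
V_{10}&10&1&1&3&2\ell_1-2\sigma_{11}+\sigma_2
\end{array}
\]
The integer $m$ will be the multiplicity of our singular point. The integer $k$ enters the usual description by residues of the cotangent space $E=\H^1(X,\Omega^2_X)=\H^1(X,T_X\otimes K_X)$ of $JX$.
\begin{itemize}
\item For $V_2$ and $V_4$, $E$ is the quotient of $\H^0(P,\O(k))$ by the polars $\partial_vF$. For $V_1$ it is the quotient by $\partial_yF$, and for $V_4'$ there is no relation.
\item For $V_6$, $E$ is spanned by the quadratic forms and by symbols $y_1l$, with $l$ linear. The relations are $F_1$ and $\partial_vF+y_1\partial_vF_1$.
\item For $V_{10}$, $E$ is spanned by the linear forms and two symbols $y_1,y_2$. The relations are $F_1$ and $F_2$.
\end{itemize}
Here a form $A$ of degree $k$ stands for the residue of $A\,\Omega/(F\prod F_i)$, or for $A\,\Omega/F^{3/2}$ on a double cover. The symbol $y_jA$ stands for the residue of $A\,\Omega/(F_j\prod F_i)$.

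Call a union $Z\subset P$ of $n$ disjoint lines \emph{admissible} if:
\begin{itemize}
\item for $V_4'$ and $V_6$, the lines $\ell_1,\ell_2,\ell_3$ span the ambient projective space;
\item for $V_4$, no plane containing one of the lines meets the three others (so any three of them span $\P^4$).
\end{itemize}
There is no condition for the other types. Let $I$ be the space of forms of degree $k$ vanishing on $Z$. We view $\Sym^mI$ as a space of polynomials on $I^*$. A point $p\in P$ defines a vector in $I^*$ up to a scalar, hence a derivation $\partial_p$.

For $V_{10}$, the line $\ell_1$ lies in a unique plane $\mathrm{Gr}(2,3)\subset P$. We use adapted Pl\"ucker coordinates $x=(x_0,\xi,\eta)$, where $\xi$ is a $2\times3$ matrix and $\eta\in\C^3$. This plane is $x_0=\xi=0$. Where $x_0\ne0$, the Grassmannian is given by $x_0\eta=\xi^\#$, the vector of signed minors of $\xi$.

\begin{prop}
Let $Z$ be admissible. For every smooth $X$ containing the lines $\ell_i$, there is a point of $JX$ at which the Taylor polynomial of order $m$ of the theta function is, up to a nonzero factor, the image in $\Sym^mE$ of the following form $f$.

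{\rm a)} For the first five types, $f$ is a nonzero element of $\Sym^mI$ which depends only on $Z\subset P$ and satisfies $\partial_p^2f=0$ for all $p\in P$.

{\rm b)} For $V_{10}$, $\ f=x_0\Phi-(x_0\eta-\xi^\#)\cdot\partial_\eta\Phi$, where $\Phi=F+y_1F_1+y_2F_2$.
\end{prop}

We first find admissible lines. The three sections after that prove the Proposition, and the last one deduces the Theorem.

\section*{Lines in general position}

\begin{lem}\label{lines}
Every smooth $X$ contains an admissible set of lines. For the first five types it can be chosen so that $I\to E$ is injective, or has kernel $\C F_1$ in the case of $V_6$.
\end{lem}
\pr All our threefolds contain lines \cite{IP}, which is all we need for $V_{10}$.

For $V_1$, a general member of $|h|$ is a del Pezzo surface of degree $1$. So there is an irreducible two-dimensional family $\Psi$ of lines dominating $|h|$. If it swept out only a surface, then by Bertini this surface would meet a general member of $|h|$ in a single line. It would then belong to $|h|$, which is absurd. Thus $\Psi$ covers $X$, and its general member is free, hence avoids any given curve. Two general members of $\Psi$ satisfy the lemma.

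In the four other cases the normal bundle $N$ of a line has degree $-1$, and the Hilbert scheme of lines has pure dimension $1$. A \emph{family} will mean a component $\Gamma$ of this scheme. It sweeps out a surface $\Sigma\subset P$. We call it \emph{conical} if its lines pass through a point of $P$, the vertex. A \emph{directrix} is a line meeting all its members.

(i) \emph{If $\Sigma$ lies in a hyperplane, $\Gamma$ is conical. There is no conical family for $V_4'$ and $V_6$.}

We use that hyperplane sections of smooth complete intersections have isolated singularities. For $V_4$ and $V_6$ we have $\mathrm{Pic}(X)=\Z h$, so $\Sigma$ is the whole hyperplane section. As $K_\Sigma=0$, its lines pass through a singular point. A cone in $V_6$ would lie in a tangent $\P^3$ of $X$, which is impossible.

For the double covers, the branch locus cuts a reduced curve on the plane or quadric $\Sigma$. Since the lines have even contact with it, this curve consists of concurrent lines, and $\Gamma$ has their common point as vertex. For $V_4'$ the branch surface would be singular at that point; and every conical family in a quadric lies in a hyperplane.

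In particular, two general lines of a non-conical family are disjoint.

(ii) \emph{If the polars with respect to $v$ of the equations of $X$ vanish on $\Sigma$, then $\Gamma$ is conical with vertex $v$.}

Otherwise $v$ gives a nonzero section of $N(-1)$ on a general line. All sections of $N$ lie in the line subbundle that it generates, so $v$ lies in all tangent planes of $\Sigma$. Thus $\Sigma$ is a cone with vertex $v$. If it is not a plane, we are done. If it is a plane, $v$ is the common point of the lines found in (i).

(iii) \emph{For $V_4$ and $V_6$, no line $\rho$ meets all the lines of $X$.}

Recall that the Hilbert scheme has degree $320$, resp.\ $180$. A non-conical family with directrix $\rho$ is generically reduced. Otherwise $N=\O(1)\oplus\O(-2)$, the tangent plane of $\Sigma$ is constant along each line and contains $\rho$, and $\Sigma$ is a plane.

A conical family on a quartic has degree $4$ and multiplicity $2$. Indeed we can write $F=x_4A+g(x_1,x_2,x_3)$, where $A$ does not vanish at the vertex, and $g=x_1^3x_3+x_1^2x_2^2+\cdots$ near a general line $x_2=x_3=x_4=0$. The Hilbert scheme is then locally a plane curve. Its quadratic term sends a linear form $l(x_0,x_1)$ to the class of $x_1^2l^2$ modulo $(A,x_1^3)$, and this is nonzero for $l=x_0$.

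Suppose that $\rho$ exists. If $\rho\not\subset X$ there are at most four families, all conical, and the degree is too small. Let $\rho\subset X$. For $V_4$, the lines lie in singular fibres of the plane cubic fibration given by projection from $\rho$. The discriminant has degree $24$, so the Hilbert scheme has degree at most $2\cdot4\cdot24<320$. For $V_6$, the lines sweep out a reduced surface of class $30h$, which is contracted by the projection. Let $R$ be the exceptional divisor over $\rho$. Since $(h-R)^2h=5$ and $(h-R)^2R=3$, this surface has multiplicity $50$ along $\rho$. So $50$ lines pass through a general point of $\rho$, while B\'ezout's theorem allows at most $6$.

(iv) \emph{For $V_4$ and $V_6$, let $\Gamma,\Gamma'$ be two families, distinct if conical. Suppose that a general $\ell\in\Gamma$ lies in a plane $\Pi_\ell$ meeting all lines of $\Gamma'$. Then $\Pi_\ell$ contains the vertex of $\Gamma'$ if it is conical. Otherwise $\Gamma'$ has a unique directrix, and $\Pi_\ell$ contains it.}

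In the conical case $\Pi_\ell$ meets the hyperplane spanned by $\Sigma'$ in a directrix, which must contain the vertex. In the other case $\Pi_\ell\cap X$ contains an irreducible curve of degree $\le3$, resp.\ $\le2$, meeting all lines of $\Gamma'$. If it moved with $\ell$, then $\Sigma'$ would be a join of two such curves in birational correspondence, of degree $\le6$, resp.\ $\le4$. But $\deg\Sigma'\geq8$ by (i). So this curve is fixed, and lies in infinitely many planes: it is a line. Uniqueness follows from (i).

\smallskip
We can now choose the lines. For $V_4'$, four general lines of any family will do, by (i).

For $V_6$, pick a family $\Gamma'$. By (iii) there is a family $\Gamma$ having no directrix in common with it. Take $\ell_1\in\Gamma$ and $\ell_2,\ell_3\in\Gamma'$ general. If they did not span $\P^5$, the projections from $\ell_1$ of the lines of $\Gamma'$ would meet pairwise. They are not coplanar by (i), so they would be concurrent, contradicting (iv). The statement on the kernel follows from (ii).

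For $V_4$, by (iii) we can choose families $\Gamma_1,\dots,\Gamma_4$ with no common directrix and no conical family repeated. Suppose that for general $\ell_i\in\Gamma_i$ a plane through $\ell_1$, say, meets the three other lines. Projection from $\ell_1$ gives three nonconstant families of lines in $\P^2$ such that any three lines, one from each, are concurrent. They all pass through one point, so we get a plane $\Pi_{\ell_1}$ as in (iv). The vertices or directrices of $\Gamma_2,\Gamma_3,\Gamma_4$ lie in all these planes, so they span a line. This line is a common directrix, a contradiction.

For $V_2$, take five general lines of a non-conical family if there is one. Suppose that all families are conical. The Abel--Jacobi images of the families generate $JX$. Indeed for general $X$ the Abel--Jacobi map has nonzero differential (see (\ref{aj}) below) and the monodromy is irreducible; and generating $JX$ is a property of the cohomology class of the image cycle, so it specializes.

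Now a vertex on the branch surface carries a single pencil, which by (i) is parametrized in $X$ by a curve of genus $2$. At any other vertex, the directions of the lines are the common zeros of the terms of degrees $4,5,6$ of $\sqrt F$. They lie on a plane curve of degree $\le6$, so they contribute at most $10$ to $\dim JX=52$. Hence there are more than five vertices, and general lines through five of them are disjoint.

Finally, for $V_2$ and $V_4$, the points $v$ such that $\partial_vF$ vanishes on $\ell_1$ form a linear space of dimension $\le2$. By (ii), for general $\ell_1$ it contains no vertex of the other chosen families, and each further general line lowers its dimension. So no polar lies in $I$.\qed

\section*{A canonical theta divisor}

Let $\tau$ be the cycle $h^2$ for $V_2,V_4,V_6$, the cycle $\sigma_2$ for $V_{10}$, and $0$ for $V_4',V_1$. We always take the tautological cycles in general position. The Chern classes of the ambient spaces give $\tau\equiv c_1^2+c_2 \pmod 2$. Note also that $a\equiv\tau\cap X \pmod 2$. Chains with a given boundary will be taken modulo boundaries.

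\begin{lem}\label{quad}
To each smooth $X$ and each $3$-chain $\zeta$ mod $2$ with boundary $\tau\cap X$ one can attach, continuously in families, a quadratic refinement $q_\zeta$ of the intersection form on $\H_3(X,\Z/2)$, such that
\[q_{\zeta+\gamma}=q_\zeta+(\gamma\cdot-)\qquad\hbox{and}\qquad q_\zeta(\delta)=1+\zeta\cdot\delta\]
for every class $\gamma$ and every vanishing sphere $\delta$ of a node outside $\tau$.
\end{lem}
\pr Take a general affine line in the space of equations. We get a smooth fourfold $\mathcal X$ with Wu class $v_4=\tau$. Choose a distinguished system of vanishing spheres $\delta_i$ in a fibre, with thimbles disjoint from $\tau$.

A relation $\sum n_i\delta_i=0$ mod $2$ gives a $4$-cycle in $\mathcal X$, made of thimbles and of a chain in the fibre. Its self-intersection is $\sum n_i+\sum_{i<j}n_in_j\,\delta_i\cdot\delta_j$, and its intersection with $\tau$ is $\sum n_i\,\zeta\cdot\delta_i$. These agree by Wu's formula. This is exactly the condition for the existence of a refinement $q_\zeta$ with the required values on the $\delta_i$. We define the other $q_{\zeta+\gamma}$ by the first formula.

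The Picard--Lefschetz transformation sends $\zeta$ to $\zeta+(\zeta\cdot\delta_i)\delta_i$, and a refinement $q$ to $q+(q(\delta_i)+1)(\delta_i\cdot-)$. So it preserves our rule. For $V_1$ there is one more degeneration, when $F$ vanishes at the vertex of $P$. It is the quotient of a nodal one by $\pm1$, so its variation takes values in the multiples of $2[\mathbb{RP}^3]$ and is zero mod $2$. By Zariski's theorem the rule is invariant under the whole monodromy group. Since all vanishing spheres are conjugate, the lemma follows.\qed

\medskip
Let $\Theta_q$ be the symmetric theta divisor attached to $q$. If $\zeta$ is an integral chain with boundary $a$, the divisor
\[\Theta_a=\Theta_{q_\zeta}+\frac12\int_\zeta\ \subset JX\]
does not depend on $\zeta$. We will study its equation $\theta$ at the origin. Adding $2a'$ to $a$ translates $\Theta_a$ by $\AJ(a')$.

Consider a degeneration $X_t$ with unipotent monodromy $T$, and let $\Lambda\subset\H_3(X_t,\Z)$ be the saturation of the image of $T-1$. In normalized coordinates $(u,z)$, with $u\in\Lambda\otimes\C$, the Fourier expansion of $\theta$ in $u$ reads
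\begin{equation}\label{fourier}
\theta=\sum_\zeta t^{Q(\zeta)/8}\,c_\zeta(t)\,e^{\pi i\,\zeta\cdot u}\,\theta_\zeta(z,t)\ ,\qquad c_\zeta(0)\ne0\ .
\end{equation}
Here $\zeta$ runs over the chains with boundary $a$ such that $q_\zeta$ vanishes on $\Lambda$, modulo $\Lambda^\perp$. The function $\theta_\zeta(z,0)$ defines $\Theta_{q_\zeta}+\frac12\int_\zeta$ on the abelian part of the limit, and $Q(\zeta)=|\zeta\cdot(T-1)\zeta|$.

Indeed these chains are the $\zeta_0-2\gamma$, where $\gamma$ is the usual summation index. The coefficients of $\log t$ in the periods and in $\int_{\zeta_0}$ are both given by the pairing with $T-1$, and completing the square gives the exponent. With this normalization, $|\theta(0)|$ is the canonical norm of $\theta$ at the origin, up to bounded factors and powers of $\log|t|$.

\section*{The leading term}

Fix an admissible $Z$. For complete intersections, let $B$ be the space of equations vanishing on $Z$, graded by the degree in each $F_j$. For double covers, let $B$ be the space of $(F,c_1,\dots,c_n)$ with $F_{|\ell_i}=c_i^2$. This is an affine space, graded with $F$ of weight $2$ and the $c_i$ of weight $1$.

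The forms of the degree of any one equation generate the ideal sheaf of $Z$. Those of degree $\deg F$ separate tangent vectors outside $Z$, except, for $V_4'$, along a line meeting the four $\ell_i$. A dimension count shows that outside codimension $2$ in $B$, a singular member has one node, away from $a$; for $V_1$ we must add the degeneration at the vertex met above. A general point of $P$ occurs as such a node.

Over this open subset of $B$ the spaces $E$ extend to the Hodge bundle $\overline E$. The restriction of $\O(\Theta_a)$ to the zero section extends to a line bundle $\N$, by requiring that $\theta$ have a finite limit which is not identically zero. The first Taylor coefficient of $\theta$ which does not vanish identically on $B$, say of order $j$, is a section $\theta_j$ of $\Sym^j\overline E\otimes\N$.

At a nodal member, Lemma \ref{quad} shows that $\zeta\cdot\delta$ is odd in (\ref{fourier}), and $Q(\zeta)=(\zeta\cdot\delta)^2$. This has two consequences. First, a generator of $\N$ has norm $O(|t|^{1/8})$ up to logarithms. This order is exact when $\delta$ is primitive, as it is for complete intersections. Second, the limit of $\theta$ involves at most two exponentials in $u$, so it satisfies a monic second order equation in $\partial_\delta$ with constant coefficients. Its lowest order term gives
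\begin{equation}\label{harm}
\partial_\delta^2\theta_j=0\ .
\end{equation}
Up to a scalar, the period along $\delta$ of a form $A$ is its value at the node $p$. The symbols $y_i$ take as values the Lagrange multipliers, for which $F+\sum y_iF_i$ is singular at $p$ on $P$.

\begin{lem}\label{deg}
The divisor $\Theta_a$ has multiplicity at least $m$ at the origin. For the first five types, $\theta_m$ is the image of an element $f$ of $\Sym^m\H^0(P,\O(k))$ which is constant on $B$. For $V_{10}$,
\[\theta_m=\alpha(F)+y_1\beta_1(F_1)+y_2\beta_2(F_2)\ ,\]
where $\alpha$ and the $\beta_i$ are linear maps with values in cubic, resp.\ quadratic, forms on $\P^9$.
\end{lem}
\pr We compute degrees on a general family $\mathcal X\to\P^1$ containing $Z$. For complete intersections one equation moves in a pencil; for double covers $F$ is quadratic in the parameter and the $c_i$ are linear. Let $\nu$ be the number of nodal fibres and $\lambda=\deg\overline E$.

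The description of $E$ by residues remains valid for $\overline E$. Indeed the residues are sections of $\overline E$, and they span a bundle of positive degree on $\P^1$. If they failed to generate along the discriminant, which is irreducible, we would have $\lambda>\nu$. But the parabolic cohomology of $\H^3$ has dimension $\nu-4\dim JX$, and contains $\H^0(\overline E(-2))$ and its conjugate \cite{Zu}. This gives $\lambda\le\nu/2$. For $V_1$, apply this to the sextics $F(x,x_3^2)$, which are nodal in both degenerations, and take invariants under $x_3\mapsto-x_3$.

The curvature of the canonical metric on $\N$ is $\frac12c_1(\overline E)+\frac14\AJ(a)^*\omega$, where $\omega$ is the flat $2$-form given by the polarization. The class of the normal function $\AJ(a)$ is the Leray component of the class of $a$ in $\H^4(\mathcal X)$ \cite{Zu}. As $a$ is homologically trivial on the fibres, this gives $\int\AJ(a)^*\omega=a^2/2$. Each node contributes at least $1/8$, and the other singular fibres of $V_1$ contribute a nonnegative amount. Therefore
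\[\deg\N\le\frac{4\lambda-\nu+a^2}{8}\ ,\]
with equality for complete intersections.

A generator of $E$ is a section of $\overline E(-s)$, where $s$ is the exponent of the moving equation in its denominator; for double covers $s=3$. With the relations, this gives $\lambda$. The number $\nu$ is the degree of the discriminant, doubled for double covers, and follows from Euler characteristics. (For $V_1$, the discriminant of $F(x,x_3^2)$ splits with degrees $500=1+75+2\cdot212$.)

Let $d$ be the degree of the moving equation. Let $Y$ be the variety defined by the other equations, with $Y=P$ for double covers. Each line gives a surface in $\mathcal X$ of self-intersection $2d-\deg N_{\ell/Y}$, orthogonal to the tautological part of $a$. We find:
\[
\begin{array}{c|cccc|cc|cc}
 &V_2&V_4'&V_1&V_4&V_6,\,F_1&V_6,\,F&V_{10},\,F_{1,2}&V_{10},\,F\\ \hline
\lambda&164&90&65&65&27&40&12&18\\
\nu&1000&568&424&405&171&258&84&126\\
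a^2&200&112&72&81&39&50&12&14\\
\deg\N\le&-18&-12&-12&-8&-3&-6&-3&-5
\end{array}
\]

The relations defining $E$ become dependent only in codimension $>m+1$ in $B$. So for $j\le m$ the Koszul complex resolves the $j$-th symmetric power of this presentation, which is therefore reflexive. Thus $\theta_j$ can be written as a polynomial in the generators whose coefficients are homogeneous polynomials on $B$. The coefficient of a monomial has degree $\deg\N+\sum s$, the sum being over its factors.

For $j<m$ the degree in $F$ is negative. For $j=m$ and the first five types, only monomials in forms of degree $k$ can occur, and their coefficients are constant. For $V_{10}$ we get the stated shape.\qed

\begin{lem}\label{shape}
For the first five types, $f\in\Sym^mI$ and $\partial_p^2f=0$ for all $p\in P$. For $V_{10}$, $\theta_m$ is a constant multiple of the cubic of the Proposition.
\end{lem}
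\pr Consider the first five types, with $X$ general. When $\ell=\ell_i$ moves in $X$ the configuration stays admissible. So $\Theta_a$ has multiplicity $\ge m$ along the corresponding Abel--Jacobi image, and $\partial_\varphi\theta_m=0$ for every vector $\varphi$ tangent to it. The transpose of the differential of the Abel--Jacobi map \cite{We} is induced by the surjections
\begin{equation}\label{aj}
\H^0(P,\O(k))\longrightarrow\H^0(\ell,\O(k))\longrightarrow\H^1(\ell,N_{\ell/X}\otimes K_X)\ ,
\end{equation}
where the second arrow comes from the normal bundle sequence. So $\varphi$ is a linear form on $\H^0(\ell,\O(k))$, subject only to killing the multiples of the normal derivatives of the equations along $\ell$. As $X$ varies these forms span $\H^0(\ell,\O(k))^*$.

We must lift the identity $\partial_\varphi f=0$ from $E$ to $\H^0(P,\O(k))$. For $V_4'$ there is nothing to do. For $V_6$ the only relation is $F_1$, which can vary while $\varphi$ is fixed. For the other types we can add to $F$ any form $G$ vanishing on $Z$ and singular along $\ell$. For each $v\ne0$, the $\partial_vG$ span a space of dimension $\ge8$ for $V_2$ and $V_4$; for $V_1$ the $\partial_yG$ are not all zero. Hence a general linear form on $\H^0(P,\O(k))$ kills the relations of $F+G$ for a suitable $G$, and the identity lifts.

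Thus $f\in\Sym^mI$. For a general nodal member $I$ injects into $\overline E$, up to the variable form $F_1$ for $V_6$. So (\ref{harm}) gives $\partial_p^2f=0$.

\smallskip
Now take $V_{10}$, and let $f$ be the cubic of the Proposition. In the chart $x_0=1$, put $p=(1,\xi,\xi^\#)\in P$ and $\eta'=\eta-\xi^\#$. Taylor's formula gives
\begin{equation}\label{gm}
f=\Phi(p,y)-F(0,0,\eta')\ .
\end{equation}
Consider the variety of $(F_1,F_2,F,p,y)$ such that $p\notin\ell_1$, the three equations vanish at $p$, and $\Phi_{|P}$ is singular there. It is irreducible. On it, (\ref{harm}) says that $(p,y)$ is a singular point of the cubic $\theta_3$ on $E^*=\{F_1=F_2=0\}\times\C^2$. By (\ref{gm}), $f$ has the same property.

Take any cubic of the shape given in Lemma \ref{deg} with this property. Its derivative in $y_i$ shows that $\beta_i(F_i)$ is divisible by $F_i$ on $P$. The quotient is regular of degree $0$ in $F_i\ne0$, hence constant. Since $F_i=0$ on $E^*$, we may assume that the $\beta_i(F_i)$ vanish on $P$. Then $\alpha(F)$ vanishes at $p$, and in the same way $\alpha(F)=lF$ on $P$ for a fixed linear form $l$.

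For $f$ we have $l=x_0$. For $\theta_3$, the form $l$ is semi-invariant under the parabolic subgroup stabilizing $\ell_1$, so it is a multiple of $x_0$. It remains to show that $l=0$ forces the cubic to vanish.

In that case $d\alpha(F)_p+\sum y_i\,d\beta_i(F_i)_p$ vanishes on $T_pP$ and is a combination of $F_1$ and $F_2$. So it is zero at a general point of our variety, hence everywhere on it. Take $F=F_2=0$ and $F_1$ decomposable. The hyperplane section $F_1=0$ is singular along a plane $\mathrm{Gr}(2,3)$, so the Pl\"ucker quadric $\beta_1(F_1)$ is singular along this plane, hence zero. Such $F_1$ span $I$, so $\beta_1=0$, and likewise $\beta_2=0$. Then the cubic $\alpha(F)$ is singular along $P\cap\{F=0\}$. The secants of this variety fill $\P^9$, so $\alpha=0$.\qed

\section*{Degeneration}

To finish the proof of the Proposition, we need one $X$ containing $Z$ for which $\Theta_a$ has multiplicity at most $m$ at the origin.

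We replace the equation $F=0$ by $A_1A_2=t^2G$; for double covers we take $(w-A)(w+A)=t^2G$. At $t=0$ we get two threefolds $Y_1,Y_2$ meeting along a del Pezzo surface $S$, and we will always have $JY_2=0$. Let $C\subset S$ be the curve $G=0$, and put $K=K_S+C$.

Each line $\ell$ of $Z$ is placed in one of two ways. It may lie in one $Y_i$, with $G_{|\ell}=0$; we then put $D_\ell=\ell\cap S$. For double covers it may instead lie over $S$, with $G_{|\ell}=c^2$ and $w=tc$; we then let $D_\ell$ be the divisor of $c$. We take the data general subject to these conditions, so that $C$ is smooth. If $2\varepsilon_\ell$ is the coefficient of $\ell$ in $a$, put
\[e=\sum_{\ell\subset S}\varepsilon_\ell\,\ell\ ,\qquad D=\sum_{\ell\subset S}\varepsilon_\ell D_\ell-\sum_{\ell\subset Y_1,\ \ell\not\subset S}\varepsilon_\ell D_\ell+\sum_{\ell\subset Y_2,\ \ell\not\subset S}\varepsilon_\ell D_\ell\ .\]
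Let $a_i$ be the part of the limit of $a-2e$ which lies in $Y_i$.

\begin{lem}\label{limit}
As $t\to0$, a suitable multiple of $\theta$ tends to
\[\sum_M c_M\,e^{2\pi i\,M\cdot u}\,\theta_M(z)\,\theta_M'(z')\ ,\qquad c_M\ne0\ .\]
The sum is over the classes $M\in\Cl(S)$ which maximize $(2M-K+e)^2$ among those for which $L=M_{|C}(D)$ has degree $g(C)-1$. The function $\theta_M$ is the theta function of $JC$ centred at $L$. The function $\theta'_M$ defines the translate of a symmetric theta divisor of $JY_1$ by a half of $\AJ(a_1-2M+K)$.
\end{lem}
\pr Blowing up $S$ gives a semistable family with central fibre $Y_1\cup W\cup Y_2$. Here $W$ is a conic bundle over $S$, meeting $Y_i$ along a section $S_i$. Over $C$ it splits into two ruled surfaces $R_i$, with $R_i$ meeting $S_i$. Intersection with $R_1$ identifies $JW$ with $JC$. For $V_1$ this holds in the orbifold sense at the vertex, which is away from $C$ and $Z$; the smooth locus of $S$ is simply connected, and carries all classes of degree $0$.

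We use the standard description of such a degeneration \cite{Cl}. A chain $\zeta$ with boundary $a$ breaks into three chains, with boundaries
\[a_1-\mu_1\ ,\qquad a_W+\mu_1-\mu_2\ ,\qquad a_2+\mu_2\ .\]
Here $a_W$ is the part of the limit of $a$ in $W$, and $\mu_i$ is the trace of $\zeta$ on $S_i$, with class in $\H_2(S,\Z)=\Cl(S)$. Projecting to $S$ gives $\mu_2=\mu_1+2e$. By Mayer--Vietoris the trace identifies $\H_3(X_t,\Z)/\Lambda^\perp$ with $h^\perp\subset\Cl(S)$, and the abelian part of the limit is $JY_1\times JW$. The cycle $(T-1)\zeta$ consists of the tubes over $\mu_1$ and $\mu_2$. So, up to a constant,
\[Q(\zeta)=-\mu_1^2-\mu_2^2=-2(\mu_1+e)^2-2e^2\ .\]

Classes in $F^2\H^3$ with no period on $\Lambda$ have no residue along the $S_i$, so they are represented by relative forms without poles. Their integrals over $\zeta$ therefore tend to the Abel--Jacobi integrals of the three pieces (see \cite{GGK}). This gives $\theta'_M$.

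The cycle $a_W$ consists of full fibres and of the following curves, with coefficient $2\varepsilon_\ell$. For $\ell\subset Y_i$ we get the fibres of $R_i$ over $D_\ell$. For $\ell\subset S$ we get a section over $\ell$, which meets $R_1$ transversally over $D_\ell$. So the middle boundary meets $R_1$ in $\mu_{1|C}+2D$. Thus the factor on $JC$ is centred at a line bundle $L$ such that $L(-D)$ is a square root of $(K+\mu_1)_{|C}$.

This square root is determined by $q_\zeta$ and by the $1$-chain traced by $\zeta$ on $C$, taken mod $2$. It does not change when we add to $\zeta$ an element of $\Lambda^\perp$. These data do not involve the lines. By Lemma \ref{quad} the square root is therefore defined, and varies continuously, on all smooth curves of $|C|$.

It gives a line bundle on the generic curve of a general pencil. The Picard group of that curve is torsion free and has $\Cl(S)$ as a direct summand. Hence $K+\mu_1=2M$ for some $M\in\Cl(S)$, and $L(-D)=M_{|C}$. As $\zeta$ varies $M$ runs through a coset of $h^\perp$, and the lemma follows from (\ref{fourier}).\qed

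\medskip
\noindent\emph{Proof of the Proposition} : By semicontinuity it suffices to show that the limit has multiplicity at most $m$ at the origin. We use the Riemann--Kempf theorem (\cite{ACGH}, Ch.~VI): $\theta_M$ has multiplicity $h^0(L)$, and its leading term is the determinant of the Petri matrix $\H^0(L)\otimes\H^0(K_C-L)\to\H^0(K_C)$. We also note a consequence of Riemann--Roch:
\begin{equation}\label{rr}
\H^0(L_0+D')=\H^0(L_0)\ \hbox{ if $D'$ imposes independent conditions on $|K_C-L_0|$.}
\end{equation}
We write $D_i$ for $D_{\ell_i}$, and $l,e_1,e_2,\dots$ for a standard basis of $\Cl(S)$.

\smallskip
$V_6$. Put $\ell_1,\ell_2$ in an intersection of two quadrics $Y_1$, and $\ell_3$ in a quadric $Y_2$. There is one term, $M=h$, with $L=\O_C(1)(-D_1-D_2+D_3)$. Since $K_C=\O_C(2)$, (\ref{rr}) gives $h^0(L)=5-2=3$. All admissible triples are projectively equivalent, so we may take $\ell_1,\ell_2$ general in $Y_1$. Sums of two lines fill $JY_1$, so $\theta'_M(0)\ne0$.

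\smallskip
$V_4$. Put $\ell_1,\ell_2,\ell_3$ in a cubic $Y_1$, and $\ell_4$ in a hyperplane $Y_2$. There is one term, $M=2h$. The space $\H^0(L)$ consists of the quadrics of $Y_2$ containing $\ell_4$ and three non-collinear points outside $\ell_4$, so $h^0(L)=4$. Triples of disjoint lines spanning $\P^4$ are projectively equivalent, and sums of three lines fill $JY_1$ \cite{CG}. So again $\theta'_M(0)\ne0$.

\smallskip
$V_{10}$. The $Y_i$ are quintic del Pezzo threefolds, with $\ell_1\subset Y_1$. The terms are the five classes with $M\cdot h=3$ and $M^2=1$. For each of them $h^0(L)=h^0(M_{|C}-D_1)=2$. These classes are linearly independent, so a first order differential operator in $u$ isolates one term. The multiplicity is therefore at most $3$.

\smallskip
$V_1$. Put both lines in $Y_1$. There is one term, $M=2h$, with $L=\O_C(2)(-D_1+D_2)$. Since $K_C=\O_C(4)$, (\ref{rr}) gives $h^0(L)=7-3=4$.

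\smallskip
$V_4'$. Triples of disjoint lines of $P$ spanning $\P^4$ form one orbit of $\mathrm{Sp}_4$, by Witt's theorem. So we can put $\ell_1,\ell_2,\ell_3$ in a smooth quartic del Pezzo surface $S$, as $e_1,e_2,e_3$. We put $\ell_4$ in $Y_1$.

The class $2M-K+e$ has degree $1$ and is congruent mod $2$ to the line $l-e_4-e_5$. So there is one term, $M=5l-2\sum e_i$. Put $D_e=D_1+D_2+D_3$, so that $e_{|C}=2D_e$. The class $K-M-e$ is nef, so every section of $M+e$ on $C$ extends to $S$. If it vanishes on $D_e$ it vanishes on $e$, because $(M+e)\cdot e_i=1$ for $i\le 3$. Thus $\H^0(M_{|C}+D_e)=\H^0(S,M)$, which has dimension $6$.

The system $|M|$ contracts one line and embeds the resulting surface, so it separates the two points of $D_4$. Hence $h^0(L)=4$.

\smallskip
$V_2$. Put $\ell_1,\ell_2,\ell_3$ in a smooth cubic $S$, as $e_1,e_2,e_3$; put $\ell_4$ in $Y_1$ and $\ell_5$ in $Y_2$. The class $2M-K+e$ has degree $0$ and is congruent mod $2$ to the root $l-e_4-e_5-e_6$. So there are two terms,
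\[M_+=h+\bigl(5l-2\textstyle\sum e_i\bigr)\ ,\qquad M_-=h+(4l-2e-e_4-e_5-e_6)\ ,\]
and $M_++M_-+e=K$. As in the previous case $\H^0(M_{\pm|C}+D_e)=\H^0(S,M_\pm)$, which has dimension $9$.

Each $M_\pm$ is the sum of $h$ and a twisted cubic class, so the collinear triples $D_4$ and $D_5$ each impose independent conditions on it. By (\ref{rr}), $\H^0(L_\pm)$ is the space of sections of $M_\pm$ vanishing on $D_4$, and $\H^0(K_C-L_\pm)$ is the space of sections of $M_\mp$ vanishing on $D_5$. Both have dimension $6$.

It remains to see that the two Petri determinants cannot cancel. They are polynomials on $\H^0(K_C)^*=\H^0(S,K)^*$; differentiate them along five general points of $S$. We obtain two sections of $K$. Each vanishes on $e$, on an irreducible curve of $|M_+|$ and on an irreducible curve of $|M_-|$. The curve of $|M_+|$ contains $D_5$ for $L_-$ but not for $L_+$. So the determinants are not proportional, and the multiplicity is $6$.\qed

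\section*{Proof of the theorem}

Suppose that $JX$ is a product of Jacobians, and choose $Z$ as in Lemma \ref{lines}. By Riemann--Kempf, the leading term of the theta function at a point of its divisor is $\det\mathcal M$. Here $\mathcal M$ is a matrix of linear forms on $E^*=T_0(JX)$, block diagonal with Petri matrices as blocks. It has rank $\le1$ on the cones over the canonical images of the curves, and these cones span $E^*$.

\medskip
\emph{Type $V_{10}$.} We claim that $f$ has no singular point on $E^*$ with $x_0\ne0$. At such a point we would have $f=0$ and $df=\kappa_1dF_1+\kappa_2dF_2$. Use the coordinates $(\xi,\eta',y)$ of (\ref{gm}).

The derivatives in $y$ give $F_i(p)=0$, hence $F_i(0,0,\eta')=0$, for $i=1,2$. The Euler derivative in $\eta'$ then gives $F(0,0,\eta')=0$, so $F(p)=0$. The derivatives in $\xi$ show that $F+\sum(y_i-\kappa_i)F_i$ is singular at $p$ on $P$. This contradicts the smoothness of $X$.

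The form $x_0$ is nonzero on $E^*$, since the hyperplane section $x_0=0$ of $P$ is singular along $\ell_1$. So $f$ is nonzero on $E^*$, and its singular points lie in a hyperplane. But the singular points of a $3\times3$ determinant $\det\mathcal M$ span $E^*$, a contradiction.

\medskip
\emph{The other types.} For $V_6$ we replace $P$ by the quadric $F_1=0$, which has rank $\ge5$, and $I$ by $I/\C F_1$. The form $f$ stays nonzero, because the condition $\partial_p^2f=0$ prevents it from having a linear factor. In all cases we now have $I\subset E$ and $f=\det\mathcal M$, and the homogeneous coordinate ring of $P$ is factorial.

\begin{lem}\label{kempf}
There are forms $s_1,\dots,s_m$ of one degree and $t_1,\dots,t_m$ of the complementary degree, each set linearly independent, such that $\mathcal M_{ij}=s_it_j\in I$.
\end{lem}
\pr Let $\mathcal V\subset E^*$ be the preimage of the cone over the image of $P$ in $I^*$. It is irreducible and spans $E^*$, and $\partial_U^2f=0$ for $U\in\mathcal V$.

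Choose $h^0(L)$ general points on each curve, and bases dual to them. The matrices $\mathcal M(U')$, for $U'\in E^*$, then include all diagonal matrices. For $U\in\mathcal V$, the polynomial $\det\mathcal M(U'+tU)$ has degree $\le1$ in $t$. So all principal minors of $\mathcal M(U)$ of order $\ge2$ vanish.

For general $U\in\mathcal V$ the diagonal entries are nonzero, and we can scale the rows to make them $1$. The minors of orders $2$ and $3$ give $\mathcal M_{ij}\mathcal M_{ji}=1$ and $\mathcal M_{ij}\mathcal M_{jk}\mathcal M_{ki}=1$. Thus $\mathcal M$ has rank $\le1$ on $\mathcal V$. In particular it has only one block.

If $U_0\in I^\perp$, then $\mathcal M(U+tU_0)$ has rank $\le1$ for all $U\in\mathcal V$ and all $t$. If $\mathcal M(U_0)$ were nonzero, all the $\mathcal M(U)$ would share its image, or all would share its kernel, and $f$ would vanish. So the entries of $\mathcal M$ lie in $I$.

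They form a matrix of rank one over a factorial ring, whence the factorization. Linear independence follows from $f\ne0$.\qed

\medskip
Each $\ell_i$ lies in the base locus of the $s$'s or in that of the $t$'s.

For $V_6$ these base loci are contained in two planes, which cannot contain three disjoint lines.

For $V_2$ we have six quadrics and six cubics. Two disjoint lines lie on only four independent quadrics, so the cubics contain four of the lines. But four disjoint lines impose independent conditions on cubics, and lie on only four of them.

For $V_4$ and $V_4'$ we have four linear forms, with a single common zero, and hence four quadrics containing $Z$. Choose linear forms $u_i,z_i$ on $\P^4$, with $\sum z_i=0$, such that $\ell_i$ is given by $u_j=u_k=z_i=0$ for $\{i,j,k\}=\{1,2,3\}$. The quadrics containing these three lines are spanned by the six forms $u_iu_j$ and $u_iz_i$. They cut out the reduced union of the three lines and of their transversal.

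For $V_4'$, the line $\ell_4$ therefore imposes at least two more conditions, which leaves at most three quadrics on $P$. For $V_4$, the line $\ell_4$ misses the planes $u_i=u_j=0$, so the $u_iu_j$ are independent on it, and again only three quadrics are left. Both cases are impossible.

For $V_1$ the $s_i$ and $t_j$ have degree $2$. Only one form of degree $2$ vanishes on both lines. So, up to transposition, the $s_i$ span the forms of degree $2$ vanishing on $\ell_1$, and the $t_j$ span those vanishing on $\ell_2$. Their products span $I$, which has dimension $12$. This holds for all general pairs $(\ell_1,\ell_2)$ in the family $\Psi$ of Lemma \ref{lines}. For a dense set of pairs $\mathcal M$ is a Petri matrix of the same curve $C$.

Let $U\ne0$ lie on the cone over the canonical image of $C$. It is a linear form on $\H^0(P,\O(4))$ which kills $\partial_yF$, and $(U(s_it_j))$ has rank $\le1$ for all these pairs. View its restriction $U_1$ to the forms in $x$ as a quartic in the dual variables. Since $\Psi$ dominates $|h|$, all second polars of $U_1$ along two linear forms have rank $\le1$. So its first polars are cubes, and $U_1$ is a fourth power.

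If $U_1=0$, the rank condition shows that $U$ kills the terms linear in $y$, and $U(\partial_yF)=0$ then gives $U=0$. So $U_1$ is the evaluation at a nonzero $x$. The rank condition, applied to the row and the column involving $y$, now shows that $U$ is the evaluation at a point $(x,y)$.

We get a morphism $\phi:C\to P$, and a general $\ell_1$ misses its image. Then the $s_i$ generate $\phi^*\O(2)$, which is therefore the moving part of $|L|$ or of $|K_C-L|$. So $h^0(\phi^*\O(2))=4$, and the products $s_it_j$ span a space of dimension at most $10$ on $C$. But they span the $12$-dimensional subspace $I$ of $\H^0(K_C)$. This contradiction completes the proof.\qed

\begin{rem}
Smoothness cannot be dropped from the Corollary. A very general quartic double solid with seven nodes is not even stably rational \cite{V2}, yet the intermediate Jacobian of its desingularization has dimension $3$, and so is a product of Jacobians.
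\end{rem}

\begin{thebibliography}{ACGH}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves} I. Springer (1985).
\bibitem[Ba]{Ba} F. Bardelli, \emph{Polarized mixed Hodge structures: on irrationality of threefolds via degeneration}. Ann. Mat. Pura Appl. 137 (1984), 287--369.
\bibitem[B1]{B1} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}. Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 309--391.
\bibitem[B2]{B2} A. Beauville, \emph{Non-rationality of the symmetric sextic Fano threefold}. arXiv:1102.1255.
\bibitem[CCK]{CCK} L. Carazolli, L. Cavenaghi, L. Katzarkov, M. Kontsevich, P. Muniz Martins, \emph{A quantum connection approach to rationality}. arXiv:2610.06669.
\bibitem[Cl]{Cl} H. Clemens, \emph{Degeneration of K\"ahler manifolds}. Duke Math. J. 44 (1977), 215--290.
\bibitem[CG]{CG} H. Clemens, P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}. Ann. of Math. 95 (1972), 281--356.
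\bibitem[Co]{Co} A. Collino, \emph{A cheap proof of the irrationality of most cubic threefolds}. Boll. Un. Mat. Ital. B 16 (1979), 451--465.
\bibitem[DK]{DK} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}. Algebr. Geom. 5 (2018), 15--76.
\bibitem[DM]{DM} O. Debarre, G. Mongardi, \emph{Gushel--Mukai varieties with many symmetries and an explicit irrational Gushel--Mukai threefold}. arXiv:2101.01959.
\bibitem[F]{F} B. Farb, \emph{Irrationality of the general smooth quartic $3$-fold using intermediate Jacobians}. Adv. Math. 465 (2025), 110160.
\bibitem[GGK]{GGK} M. Green, P. Griffiths, M. Kerr, \emph{N\'eron models and limits of Abel--Jacobi mappings}. Compos. Math. 146 (2010), 288--366.
\bibitem[HS]{HS} M. Hopkins, I. Singer, \emph{Quadratic functions in geometry, topology, and M-theory}. J. Differential Geom. 70 (2005), 329--452.
\bibitem[IM]{IM} V. Iskovskikh, Yu. Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}. Mat. Sb. 86 (1971), 140--166.
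\bibitem[IP]{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}. Encyclopaedia Math. Sci. 47, Springer (1999).
\bibitem[S]{S} V. Shokurov, \emph{Prym varieties: theory and applications}. Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983), 785--855.
\bibitem[T]{T} A. Tyurin, \emph{The middle Jacobian of three-dimensional varieties}. J. Soviet Math. 13 (1980), 707--745.
\bibitem[V1]{V1} C. Voisin, \emph{Sur la jacobienne interm\'ediaire du double solide d'indice deux}. Duke Math. J. 57 (1988), 629--646.
\bibitem[V2]{V2} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}. Invent. Math. 201 (2015), 207--237.
\bibitem[We]{We} G. Welters, \emph{Abel--Jacobi isogenies for certain types of Fano threefolds}. Math. Centre Tracts 141, Amsterdam (1981).
\bibitem[W]{W} E. Witten, \emph{Five-brane effective action in M-theory}. J. Geom. Phys. 22 (1997), 103--133.
\bibitem[Z]{Z} Y. Zhang, \emph{Rationality of Fano threefolds and intermediate Jacobians}. arXiv:2611.37782.
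\bibitem[Zu]{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}. Ann. of Math. 109 (1979), 415--476.
\end{thebibliography}

\end{document}
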